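\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{defn}[equation]{Definition}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fF}{\mathfrak{F}}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GSp}{GSp}
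\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cd}{cd}

\title[Selmer groups and Rankin--Selberg $L$-values]{Selmer groups at non-central values of Rankin--Selberg $L$-functions for $\GL_{n_1}\times\GL_{n_2}$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11F80; 11F67, 11R34}

\begin{document}
\maketitle
\tableofcontents

\section{\bf Introduction}

This article proves cases of the Bloch--Kato conjecture for Rankin--Selberg $L$-functions of $\GL_{n_1}\times\GL_{n_2}$ over a totally real field $F$. The ranks are arbitrary, and neither factor need be self-dual. The method is to turn a Selmer class into a reducible Galois representation, of the kind that an Eisenstein series would have, and to prove that this representation is automorphic on a definite unitary group. Such a group has no Eisenstein series, and so the class must vanish.

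\medskip

Let $\sigma_1,\sigma_2$ be unitary cuspidal representations that are cohomological up to twist. If their cuspidal width $\ell$ is positive, then $L(s,\sigma_1\times\sigma_2)$ has the $\ell$ critical points $1-\ell/2,\dots,\ell/2$; see \S\,\ref{sec:critical}. Harder and Raghuram \cite{HR} showed by Eisenstein cohomology that ratios of successive critical values are algebraic up to a period, and they asked about the meaning of the primes that divide these numbers. Bloch and Kato \cite{BK} explain such primes by the orders of Selmer groups. Their formula presupposes that these groups are finite, and it is this finiteness that we prove.

Let $\rho_1,\rho_2$ be the $p$-adic Galois representations of $\sigma_1,\sigma_2$, twisted so that $V=\rho_1\otimes\rho_2$ has motivic weight $w$. Then $V$ and $V^\vee(1)$ correspond to the points $-w/2$ and $1+w/2$. We assume that $p>2(n_1+n_2)^2$ splits completely in $F$, that the $\rho_i$ are ordinary, and that they satisfy the residual hypotheses of \S\,\ref{sec:hyp}. These hold for large $p$ in the usual large image situations (Lem.\,\ref{lem:large}). Let $\delta_i$ be the smallest gap between two Hodge--Tate weights of $\rho_i$, with $\delta_i=\infty$ if $n_i=1$, and suppose that $\delta_1,\delta_2\ge2$. Our main result, Thm.\,\ref{thm:main}, gives
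$$
H^1_f(F,V)=H^1_f(F,V^\vee(1))=0\qquad\text{for}\quad 2\le w\le\min(\ell,\delta_1+\delta_2)-2 .
$$
If $\ell\le\delta_1+\delta_2$, this covers every critical point at distance at least $3/2$ from the centre. That is so when $n_2=1$, when the two sets of weights interlace, and for $\Sym^af\times\Sym^bg$ with $f,g$ of weight at least $3$. The theorem also covers non-critical twists, where it gives the predicted dimensions of both Selmer groups and cases of Jannsen's conjecture \cite{Jan}. It is a statement about Galois representations, and the automorphy of $\rho_1$ and $\rho_2$ is not used.

\medskip

As far as we know, results of this type in the literature are limited to small ranks or to special points. Euler systems treat $\GL_2\times\GL_1$ (Kato \cite{Kato}), $\GL_2\times\GL_2$ (Kings--Loeffler--Zerbes \cite{KLZ}), and $\GSp_4$ and $\GSp_4\times\GL_2$ (Loeffler--Zerbes \cite{LZ1,LZ2}). In arbitrary rank, Liu--Tian--Xiao--Zhang--Zhu \cite{LTXZZ} treat the central point for conjugate self-dual representations of $\GL_n\times\GL_{n+1}$, and Taylor--Wiles patching treats the adjoint representation at $s=1$; see Newton--Thorne \cite{NT} and A'Campo--Hevesi--Thorne--Whitmore \cite{AHTW}.

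\medskip

We now describe the proof. A non-zero Selmer class gives an extension $y_1$ of $\rho_2^\vee$ by $\rho_1$ in which the subobject has the larger weight. In \S\,\ref{sec:galois} we form a symplectic representation $y=y_1\oplus y_1^\vee\mu$ with four constituents. The weight of $\mu$ is a free parameter. We choose it so that the Hodge--Tate weights of the two summands are shuffled nearly evenly, a condition analogous to the balanced Kostant representatives of \cite{HR}. It forces every locus of reducible deformations of $\bar y$ to have positive expected codimension (Prop.\,\ref{prop:stable}).

In \S\,\ref{sec:aut} we find an automorphic lift of $\bar y$ over a suitable CM field. In \S\,\ref{sec:def} we add Taylor--Wiles primes, one reducibility type at a time, until the expected codimensions become true lower bounds (Prop.\,\ref{prop:bad}). In \S\,\ref{sec:main-aut} Grothendieck's connectedness theorem then shows that every ordinary lift of $\bar y$ is automorphic, including the reducible ones. Applied to $y$, this contradicts the Jacquet--Shalika bound.

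The use of connectedness for residually reducible representations is due to Skinner and Wiles \cite{SW}. It was extended to $\GL_n$ by Thorne \cite{Tho15} and Allen--Newton--Thorne \cite{ANT}, under the assumptions that the residual constituents are conjugate self-dual and that there is a Steinberg place. Neither assumption holds for $y$. The device of patching first, in order to make the reducible locus small, appears in rank two in Dotto--Thorne \cite{DT}. We also use Taylor's Ihara avoidance \cite{Tay} and patching by ultrafilters \cite{Sch}. Our argument reverses Ribet's method \cite{Rib}, as developed for unitary groups by Bella\"iche and Chenevier \cite{BC}, which produces Selmer classes from reducible automorphic points.

\medskip

The method does not reach the points $s=1/2,\,1,\,3/2$ or their reflections. It says nothing about non-ordinary primes, and it does not compute the order of a Selmer group. In summary, the principal result is:
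\begin{itemize}
\item Vanishing of Rankin--Selberg Selmer groups at non-central points. See Thm.\,\ref{thm:main}.
\end{itemize}
The steps towards it are:
\begin{itemize}
\item A stability inequality for the representation attached to a Selmer class. See Prop.\,\ref{prop:stable}.
\item A bound for the reducible and singular loci of a patched deformation ring. See Prop.\,\ref{prop:bad}.
\item An automorphy theorem that applies to reducible lifts. See Thm.\,\ref{thm:aut}.
\end{itemize}

\section{\bf Galois representations and Selmer groups}\label{sec:galois}

\subsection{The hypotheses}\label{sec:hyp}

Let $F$ be totally real of degree $d$. Fix $n_1,n_2\ge1$, and put $n=n_1+n_2$ and $N=2n$. Let $p>2n^2$ be a prime that splits completely in $F$. Let $\cO$ be the ring of integers of a finite extension of $\Q_p$, with uniformizer $\varpi$ and residue field $k$; we enlarge it when needed. A bar denotes reduction modulo $\varpi$. The cyclotomic character $\ep$ has Hodge--Tate weight $-1$, Frobenius elements are geometric, and $G_v$ is a decomposition group at $v$.

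Let $\rho_i:G_F\to\GL_{n_i}(\cO)$, $i=1,2$, be continuous and unramified almost everywhere. Put $V=(\rho_1\otimes\rho_2)[1/p]$ and $\bar W=\bar\rho_1\oplus\bar\rho_2^\vee$. We assume the following.
\begin{itemize}
\item[(Ord)] There are integers $w_i$ and, for $v\mid p$, sets $H_{i,v}=-H_{i,v}$ of $n_i$ half-integers with the following property. The restriction $\rho_i|_{G_v}$ is conjugate to an upper triangular representation with de Rham diagonal characters, whose Hodge--Tate weights are the numbers $w_i/2+h$, $h\in H_{i,v}$, in increasing order.
\item[(NA)] For $v\mid p$, each Jordan--H\"older factor of $V|_{G_v}$ of positive Hodge--Tate weight is non-trivial modulo $\varpi$.
\item[(Im1)] The elements $\bar W(g)$, $g\in G_{F(\zeta_{p^\infty})}$, with $n$ distinct eigenvalues span $\End(\bar\rho_1)\oplus\End(\bar\rho_2^\vee)$.
\item[(Im2)] For $U=\bar W\otimes\bar W$ and for $U=\bar W\otimes\bar W^\vee$, the $\F_p[G_F]$-modules $U$ and $U(1)$ have no common Jordan--H\"older factor.
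\end{itemize}
Put $w=w_1+w_2$. By (Im1), $\bar\rho_1$ and $\bar\rho_2^\vee$ are absolutely irreducible and not isomorphic.

\begin{defn}\label{def:bal}
For an integer $t$ with $0<t<w$, let $X_v$ be the list of the $n$ numbers
$$h+\tfrac t2\ \ (h\in H_{1,v}),\qquad h-\tfrac{w-t}2\ \ (h\in H_{2,v}).$$
We call $t$ \emph{balancing} if for each $v\mid p$ the $N$ numbers $\pm x$, $x\in X_v$, are distinct, and
$$\Big|\sum_{v\mid p}\ \sum_{x,x'\in X_v}\sgn(x+x')\Big|<dn .$$
\end{defn}

Lem.\,\ref{lem:comb} gives conditions under which such a $t$ exists.

\subsection{The symplectic representation attached to a Selmer class}

Let $t$ be balancing. The Hodge--Tate weights of $V$ are differences of distinct members of $X_v$, so none is zero. Let $V_v^+\subset V$ be the $G_v$-stable subspace that carries the negative ones. For a finite set $\Sigma$ of places containing those above $p\infty$ and the ramified ones, put
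$$\Sel_\Sigma(V)=\ker\Big(H^1(G_{F,\Sigma},V)\to\bigoplus_{v\mid p}H^1(G_v,V/V_v^+)\Big).$$
It contains $H^1_f(F,V)$, because $V/V_v^+$ has positive weights and hence $H^1_f(G_v,V/V_v^+)=0$.

\emph{From here to the end of \S\,\ref{sec:main-aut} we suppose that $\Sel_\Sigma(V)\ne0$.}

\subsubsection{\bf The construction}
Let $T=\Hom(\rho_2^\vee,\rho_1)$. Since $H^0(G_F,\bar T)=0$, we may choose a class in $H^1(G_{F,\Sigma},T)$ that lies in $\Sel_\Sigma(V)$ and is non-zero in $H^1(G_F,\bar T)$.

Choose an odd prime $q_0\neq p$ that does not divide the order of the image of $\bar W\oplus\bar\ep$, and modulo which $p$ has odd order. A prime divisor of $(p^j-1)/(p-1)$, for a large prime $j$, will do. Let $\psi$ be a character of $G_F$ of order $q_0$. Let $\omega$ be the Teichm\"uller lift of $\bar\ep$, and put
$$
y_1=\begin{pmatrix}\rho_1&*\\0&\rho_2^\vee\end{pmatrix}\otimes\psi,\qquad
\mu=\ep^{t-w_1}\omega^{w_1-t+1-N},\qquad y=y_1\oplus(y_1^\vee\otimes\mu),
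$$
where $*$ represents the chosen class. Then $y$ is symplectic with multiplier $\mu$, and $\bar\mu=\bar\ep^{1-N}$ is totally odd. The Hodge--Tate weights of $y_1$ and of $y_1^\vee\otimes\mu$ at $v$ are $(w_1-t)/2+X_v$ and $(w_1-t)/2-X_v$.

Index the constituents $\rho_1\psi$, $\rho_2^\vee\psi$ and their duals by $1,2,1^*,2^*$. Write $\fg=M_N$ in blocks $(i,j)$, with idempotents $e_i$. Then $y$ takes values in the algebra $\fa_0$ spanned by the diagonal blocks and the blocks $(1,2)$ and $(2^*,1^*)$.

Fix a complex conjugation $c$. As $p$ is odd, we may assume that $y(c)$ is block diagonal. The form $J(x,x')=\langle x,y(c)x'\rangle$ is symmetric. Its adjoint $X\mapsto X^*$ sends the block $(i,j)$ to the block $(j^*,i^*)$, and $y(cgc)^*y(g)=\mu(g)$.

\begin{prop}\label{prop:y}
\begin{enumerate}
\item The elements $\bar y^{\rm ss}(g)$, $g\in G_{F(\zeta_{p^\infty})}$, with $N$ distinct eigenvalues span the block diagonal algebra. The image of $\bar y$ spans $\fa_0$.
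\item The $\F_p[G_F]$-modules $\End(\bar y)$ and $\End(\bar y)(1)$ have no common Jordan--H\"older factor.
\item For $v\mid p$ there is a unique $G_v$-stable full flag $\Fil_v$ in $\cO^N$ with increasing Hodge--Tate weights. It is self-dual. It is the translate by an element of $\fa_0(\cO)^\times$ of a flag whose members are direct sums of submodules of the four blocks.
\end{enumerate}
\end{prop}

\begin{proof}
(1) On $G_{F(\zeta_{p^\infty})}$ the image of $(\bar W,\psi)$ is the product of the two images. If $\bar W(g)$ has distinct eigenvalues and $\psi(g)\ne1$, then $\bar y(g)$ has distinct eigenvalues. Varying $\psi(g)$ separates the two summands of $y$, so (Im1) gives the first claim. The second follows because $\bar y_1$ is not split.

(2) Up to semisimplification, $\End(\bar y)$ consists of two copies of $\bar W\otimes\bar W^\vee$, of $(\bar W\otimes\bar W)\psi^2\bar\mu^{-1}$, and of the dual of the latter. The kernel of $\bar W\oplus\bar\ep$ acts on these through $1,\psi^2,\psi^{-2}$. No two of these characters are conjugate over $\F_p$, since $-1$ is not a power of $p$ modulo $q_0$. A common factor would therefore lie in one of the three parts, contrary to (Im2).

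(3) Put $T_v^+=T\cap V_v^+$. By (NA), $H^1(G_v,T/T_v^+)$ is torsion-free, so our class is represented on $G_v$ by a cocycle with values in $T_v^+$. In bases adapted to (Ord), $T_v^+$ is spanned by the matrix units that lower the Hodge--Tate weight. So after conjugation by an element of $1+T$, the representation $y_1|_{G_v}$ preserves the flag obtained by ordering these bases by weight. The same follows for $y$. The flag is unique, hence self-dual, because the weights are distinct.
\end{proof}

\subsection{Shapes and the stability inequality}

A \emph{shape} is a $*$-stable subalgebra $\fa\subset\fg$ that is a sum of blocks and contains $\fa_0$. Put $\fa^+=\{X\in\fa:X^*=-X\}$. Let $\fb_v\subset\fg$ be the stabilizer of the reduction of $\Fil_v$, and define
$$\kappa(\fa)=\sum_{v\mid p}\big(\dim\fb_v-\dim(\fa\cap\fb_v)\big)-d\,(\dim\fg^+-\dim\fa^+).$$
This will be the expected codimension of the deformations with values in $\fa$.

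\begin{prop}\label{prop:stable}
We have $\kappa(\fa)>0$ for every shape $\fa\ne\fg$.
\end{prop}

\begin{proof}
Put $\sigma(i,j)=\frac12\sum_v\sum\sgn(h'-h)$, where $h$ and $h'$ run over the Hodge--Tate weights at $v$ of the constituents $i$ and $j$. By Prop.\,\ref{prop:y}(3) we may compute $\kappa(\fa)$ with flags that are direct sums. The fixed part of the block $(i,i^*)$ under $X\mapsto-X^*$ has dimension $n_i(n_i-1)/2$. Hence $\kappa(\fa)$ is the sum, over the blocks $(i,j)$ missing from $\fa$, of $\sigma(i,j)$, increased by $dn_i/2$ if $j=i^*$.

Put $\alpha=dn_1/2$, $\beta=dn_2/2$, $a=\sigma(1^*,1)$, $b=\sigma(2,2^*)$ and $s=\sigma(2^*,1)$. The symmetry of the sets $H_{i,v}$ and the inequalities $0<t<w$ give $a\ge\alpha$, $b\ge\beta$ and $\sigma(2,1)\ge0$. The balancing inequality reads
\begin{equation}\label{eq:bal}
|a+2s-b|<\alpha+\beta .
\end{equation}
The missing blocks contribute as follows:
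$$
\begin{array}{c|c|c|c|c|c}
(1^*,1)&(1,1^*)&(2,2^*)&(2^*,2)&(2^*,1),(1^*,2)&(1,2^*),(2,1^*)\\ \hline
\alpha+a&\alpha-a&\beta+b&\beta-b&2s&-2s
\end{array}
$$
and the pair $(2,1),(1^*,2^*)$ contributes $2\sigma(2,1)\ge0$. Write $i\preceq j$ if $\fa$ contains the block $(i,j)$. This relation is transitive, and $1\preceq2$, $2^*\preceq1^*$.

If $2\preceq1$, then $\kappa(\fa)$ is one of the numbers $\alpha+\beta\pm(a+2s-b)$, or their sum, and we conclude by \eqref{eq:bal}. Suppose from now on that $2\not\preceq1$.

If $1^*\preceq1$, then $2^*\preceq1^*\preceq1\preceq2$. The blocks $(2,2^*)$ and $(2,1^*)$ are missing, and only $(1,1^*)$ is undetermined. As $\alpha-a\le0$, we get $\kappa(\fa)\ge\beta+b-2s+\alpha-a>0$. If $2\preceq2^*$, we get in the same way $\kappa(\fa)\ge\alpha+a+2s+\beta-b>0$.

Otherwise $(1^*,1)$ and $(2,2^*)$ are both missing. The first two columns then contribute at least $2\alpha$, and the next two at least $2\beta$. This suffices if the last two pairs are both missing or both present. If only the last pair is missing, then $2^*\preceq1\preceq2$, and $\kappa(\fa)\ge2\alpha+\beta+b-2s>\alpha+a$. If only the other pair is missing, then $1\preceq2^*\preceq1^*$, and $\kappa(\fa)\ge\alpha+a+2s+2\beta>\beta+b$.
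\end{proof}

\section{\bf Automorphic tools}\label{sec:aut}

\subsection{Potential automorphy with prescribed flags}

We need a residual representation that is not semisimple, together with its flags, to be realized by an automorphic lattice. This is a small refinement of \cite[Thm.\,3.1.2]{BLGGT}, which makes no irreducibility assumption.

\begin{prop}\label{prop:dwork}
There are a finite totally real extension $F'/F$, linearly disjoint from any given finite extension, and a homomorphism $y_\pi:G_{F'}\to\GSp_N(\cO)$ with multiplier $\ep^{1-N}$, such that:
\begin{enumerate}
\item $y_\pi$ is attached to a cuspidal representation $\pi$ of weight $0$ that is an unramified twist of Steinberg at each place above $p$; in particular $y_\pi$ is ordinary and absolutely irreducible;
\item $\bar y_\pi=\bar y|_{G_{F'}}$, and at each place above $p$ the ordinary flags of $y_\pi$ and $y$ have the same reduction.
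\end{enumerate}
\end{prop}

\begin{proof}
The proof of \cite[Thm.\,3.1.2]{BLGGT} uses a symplectic $\lambda$-adic local system $\cV$ on the base of the Dwork family, with $\lambda\mid p$, over an auxiliary totally real field. It also uses a geometrically connected finite \'etale cover $\mathcal T$ of the base. A point of $\mathcal T$ is a parameter $u$ with a symplectic isomorphism $\bar y\simeq\cV_u/\lambda$ and a level structure at an auxiliary prime $l'$. It is shown there that $\cV_u$ satisfies (1) for every point over a totally real field $F'$ that is suitably linearly disjoint, provided that $u$ has negative valuation above $p$ and positive valuation above $l'$. Such points come from Moret-Bailly's theorem \cite[Prop.\,3.1.1]{BLGGT}. That theorem allows us to prescribe, at finitely many places $v$, a finite Galois extension $K_v$ of the completion and a non-empty Galois-stable open subset of $\mathcal T(K_v)$ containing the point. We only have to shrink these open sets for $v\mid p$.

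Apply the construction once and localize the resulting point at a place above $v$. We get a point of $\mathcal T(K_v)$ at which $\cV_u$ is ordinary with maximal monodromy, and we enlarge $K_v$ so that $\bar y$ is trivial on $G_{K_v}$. The finite symplectic group is transitive on self-dual flags. So we can change the level structure to make the reduction of the ordinary flag of $\cV_u$ equal to that of $\Fil_v$.

The members of this flag are the only $G_{K_v}$-stable subspaces of $\cV_u[1/p]$. By compactness there is a $j$ such that every stable direct summand of $\cV_u/\lambda^j$ reduces modulo $\lambda$ to a member of the flag. On a neighbourhood of our point the Galois module $\cV_u/\lambda^j$, with its level structure modulo $\lambda$, is constant, since finite \'etale covers have local analytic sections. Take the union of the Galois conjugates of such a neighbourhood as the open set at $v$, and apply the construction again. The new point satisfies (2).
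\end{proof}

\subsection{The choice of a CM field}\label{sec:field}

Let $F_\infty$ be the field cut out by $\bar y$ and $\ep$. Choose an imaginary quadratic field $K\not\subset F_\infty$ in which $p$ splits. All totally real extensions of $F$ below are taken linearly disjoint from $F_\infty K$. This is a condition at finite level, because $\Gal(F_\infty K/F)$ has open Frattini subgroup. It ensures that Prop.\,\ref{prop:y} remains true after restriction, also to the compositum with $K$.

There is a de Rham character $\phi$ of $G_{FK}$ with $\phi\phi^c=\ep^{1-N}\mu^{-1}$ \cite[\S\,A.2]{BLGGT}. Dividing by a Teichm\"uller character, we may assume $\bar\phi=1$. Choose a solvable totally real extension $L^+/F'$, and put $L=L^+K$, $d_L=[L^+:\Q]$, $r=(y\otimes\phi)|_{G_L}$ and $r_\pi=y_\pi|_{G_L}$. By \cite[Lem.\,4.1.2]{CHT} we can arrange the following.
\begin{itemize}
\item $L/L^+$ is unramified at all finite places, and $4\mid d_L$.
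\item $r$ and $r_\pi$ are unramified outside a finite set $S=S_p\sqcup S_0$ of places of $L^+$ that split in $L$, where $S_p$ is the set of places above $p$.
\item $\bar r$ and $\bar\ep$ are trivial on $G_v$ for $v\in S$, and $r$ and $r_\pi$ are unipotently ramified on $S_0$.
\end{itemize}
We fix a place of $L$ over each split place $v$ that we use, and regard $G_v$ as a subgroup of $G_L$. Write $g^c=cgc$. After conjugating $r_\pi$ by a matrix congruent to $1$, both $r$ and $r_\pi$ satisfy
\begin{equation}\label{eq:pol}
\rho(g^c)^*\rho(g)=\ep^{1-N}(g).
\end{equation}
The representation $r_\pi$ is still absolutely irreducible and is attached to the cuspidal base change of $\pi$. For $v\in S_p$, the diagonal characters of $r$ and $r_\pi$ are trivial on the $p$-power torsion of $G_v^{\rm ab}$. Indeed, on inertia they are restricted from $G_{\Q_p}^{\rm ab}$, which has no such torsion.

For $v\in S_p$ put $f_v=[L^+_v:\Q_p]$. Let $\kappa$ be the least of the numbers $f_v$ and $[L^+:F]\,\kappa(\fa)$, for $\fa\ne\fg$. We may replace $L^+$ by a totally real cyclic extension of large prime degree in which all places of $S$ are inert. This keeps $|S|$ and the above properties, and it multiplies $\kappa$ by the degree. By Prop.\,\ref{prop:stable} we may therefore assume:
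\begin{equation}\label{eq:big}
\text{$\kappa$ exceeds any prescribed constant depending only on $N$ and $|S|$.}
\end{equation}
Below, $O(1)$ denotes a quantity bounded in terms of $N$ and $|S|$.

\subsection{Ordinary forms on a definite unitary group}\label{sec:hida}

Let $\mathbf G/L^+$ be the unitary group in $N$ variables for $L/L^+$ that is compact at infinity and quasi-split at all finite places. Let $\Lambda$ be the completed group algebra over $\cO$ of $\prod_{v\in S_p}(\cO_v^\times(p)/{\rm torsion})^N$. It is a power series ring in $Nd_L$ variables.

A \emph{Taylor--Wiles set} is a finite set $Q$ of split places $v\notin S$ with $q_v\equiv1\bmod p$ at which $\bar r({\rm Frob}_v)$ has distinct eigenvalues, together with an ordering of these eigenvalues. Put $\Delta_Q=\prod_{v\in Q}k(v)^\times(p)^N$. Let $\chi=(\chi_{v,i})$, for $v\in S_0$ and $1\le i\le N$, be a tuple of characters of $k(v)^\times$ of order dividing $p$. We use two such tuples: the trivial one, written $1$, and one, written $\chi_0$, whose members are distinct for each $v$.

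Consider Hida's module of ordinary forms on $\mathbf G$ of Iwahori type $\chi$ on $S_0$, of level $\Delta_Q$ at $Q$, and of hyperspecial level at the other places outside $p$. Let $\cM^\chi_Q$ be its Pontryagin dual, localized at $\bar r^{\rm ss}$ and at the given orderings, and tensored with $\Lambda$. We use the following facts.
\begin{itemize}
\item[(A1)] $\cM_Q^\chi$ is finite free over $\Lambda[\Delta_Q]$, with $\Delta_Q$-coinvariants $\cM^\chi_\emptyset$. There is a Hecke-equivariant identification $\cM^{\chi_0}_Q/\varpi=\cM^1_Q/\varpi$.
\item[(A2)] The Hecke algebra is reduced. It is topologically generated by the values of a pseudocharacter $\theta$ of $G_L$, lifting $\tr\bar r$ and unramified outside $S\cup Q$, and of characters $\psi_{v,i}$ of $G_v$, $v\in S_p$. On inertia the $\psi_{v,i}$ give the action of $\Lambda$, up to the twist by $\ep^{1-i}$. For $v\in Q$, the restriction $\theta|_{G_v}$ is a sum of characters whose restrictions to inertia give the action of $\Delta_Q$. Moreover
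\begin{gather*}
\theta(g^c)=\ep^{1-N}(g)\theta(g^{-1}),\qquad \theta|_{I_v}=\textstyle\sum_i\chi_{v,i}\quad(v\in S_0),\\
\theta|_{G_v}=\textstyle\sum_i\psi_{v,i},\qquad
\theta\big(g\,(g_1-\psi_{v,1}(g_1))\cdots(g_N-\psi_{v,N}(g_N))\big)=0\quad(v\in S_p)
\end{gather*}
for all $g\in G_L$ and $g_i\in G_v$.
\item[(A3)] A characteristic zero point of the support of $\cM^1_\emptyset$ at which the $\psi_{v,i}$ are de Rham, with strictly increasing weights at every embedding, comes from an automorphic representation of $\mathbf G$. The representation $r_\pi$ defines such a point.
\end{itemize}
For Hida theory on $\mathbf G$ see \cite[\S\,2]{Ger} and \cite[\S\,4]{Tho15}. For the comparison of levels at $Q$ see \cite[\S\,5]{KT}, and for descent and base change see \cite[\S\,5]{Lab}.

Two remarks show that these results apply here. First, the smallness of the level is only used to exclude $p$-torsion in stabilizers, and $\mathbf G(L^+)$ has no $p$-torsion because $[L(\zeta_p):L]=p-1>N$. Second, the identities in (A2) are checked on the dense set of classical points. By Prop.\,\ref{prop:y}(2), no two constituents of $\bar r$ differ by $\bar\ep$. So no Speh representation occurs in the base change of such a point, and
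\begin{equation}\label{eq:isobaric}
\text{this base change is an isobaric sum of unitary cuspidal representations.}
\end{equation}
Local--global compatibility holds for each summand. The proof of ordinarity in \cite[Thm.\,2.4]{Tho15} uses only this compatibility, and so it applies to the sum.

\section{\bf Deformations and Taylor--Wiles primes}\label{sec:def}

\subsection{Patched Galois groups and deformation rings}

Fix a non-principal ultrafilter $\fF$ on $\mathbb N$. Let $L_1/L$ be cut out by $\bar r^{\rm ss}\oplus\bar\ep$. For a Taylor--Wiles set $Q$, let $G_Q$ be the Galois group over $L^+$ of the maximal pro-$p$ extension of $L_1$ unramified outside $S\cup Q$. The number of generators of its pro-$p$ subgroup fixing $L_1$ is bounded in terms of $|Q|$. Let $\Phi^j$ denote the Frattini series of that subgroup.

A \emph{Taylor--Wiles system} $Q$ is a finite family of sequences $v=(v_m)$ of places, with $q_{v_m}\to1$ $p$-adically along $\fF$, whose $m$-th terms form a Taylor--Wiles set $Q_m$ of cardinality $|Q|$. Put
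$$\Gamma_Q=\varprojlim_j\ \prod_\fF G_{Q_m}/\Phi^j .$$
The ultraproducts are finite, and $\Gamma_Q$ is topologically finitely generated. A representation or cocycle of $\Gamma_Q$ with finite coefficients is the same as a germ along $\fF$ of such objects for the $G_{Q_m}$.

The group $\Gamma_Q$ contains $c$ and a subgroup $\Gamma_Q^0$ of index two fixing $L$. It carries $\ep$ and $\bar r$, and it receives maps from $G_v$ for $v\in S$. Each $v\in Q$ gives a Frobenius element $\gamma_v$ and an inertia generator $\sigma_v$, and these commute. For $Q\subset Q'$, the group $\Gamma_Q$ is the quotient of $\Gamma_{Q'}$ by the new elements $\sigma_v$.

For $v\in S_p$ fix $\bar\alpha_v\in\GL_N(k)$ carrying the standard flag to the reduction of $\Fil_v$. For $v\in S_0$ put $\bar\alpha_v=1$. Let $R_Q$ be the complete local $\cO$-algebra that classifies tuples $(\rho,(\alpha_v)_{v\in S})$ such that:
\begin{itemize}
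\item $\rho$ is a lift of $\bar r$ to $\Gamma^0_Q$ satisfying \eqref{eq:pol}, and $\alpha_v$ lifts $\bar\alpha_v$;
\item for $v\in S_p$, the representation $\alpha_v^{-1}\rho\,\alpha_v|_{G_v}$ is upper triangular, and its diagonal characters $\psi_{v,i}$ are trivial on the $p$-power torsion of $G_v^{\rm ab}$.
\end{itemize}
Both $r$ and $r_\pi$ define points of $R_Q$. Put $\bar X_Q=\Spec R_Q/\varpi$. At $v\in Q$ every lift is a sum of $N$ characters. Hence, for $Q\subset Q'$,
\begin{equation}\label{eq:cut}
\bar X_Q\subset\bar X_{Q'}\text{ is cut out by }N(|Q'|-|Q|)\text{ equations.}
\end{equation}

A \emph{curve point} of $\bar X_Q$ is a prime of dimension one. We view it as a map $z:R_Q\to D=k'[[\tau]]$ with $k'$ finite, and put $\cK=k'((\tau))$. If a closed set is not contained in another non-empty closed set, then it has a curve point outside that set.

For a shape $\fa$, let $X_Q^\fa\subset\bar X_Q$ be the closed subscheme where $\rho$ takes values in $\fa$. Let $Y_Q(j)\subset\bar X_Q$ be the closed set where the algebra spanned by the image of $\rho$ has dimension at most $j$.

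\begin{lemma}\label{lem:shape}
We have $\dim Y_Q(j)\le N^2+\max_{\dim\fa\le j}\dim X_Q^\fa$.
\end{lemma}

\begin{proof}
Let $\cE\subset M_N(R_Q)$ be the algebra generated by the image of $\rho$. It is $*$-stable, and its reduction is $\fa_0$. Choose distinct $\lambda_i\in k$ with $\lambda_{i^*}=-\lambda_i$, and lift $\sum\lambda_ie_i$ to $x\in\cE$ with $x^*=-x$. By Hensel's lemma, $x$ has spectral idempotents $\tilde e_i\in\cE$ lifting the $e_i$, and $\tilde e_i^*=\tilde e_{i^*}$. Put $h_0=\sum e_i\tilde e_i$ and $h=h_0(h_0^*h_0)^{-1/2}$. Then $h\equiv1$, $h^*h=1$ and $h\tilde e_ih^{-1}=e_i$.

By Nakayama's lemma, $h\cE h^{-1}$ contains $\fa_0(R_Q)$. So at each point its image is a bimodule over the block diagonal algebra, and hence a shape. On the locus where this shape lies in $\fa$, the tuple $(h\rho h^{-1},(h\alpha_v))$ is a point of $X_Q^\fa$. Together with $h$, it determines $(\rho,(\alpha_v))$.
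\end{proof}

\subsection{Dual Selmer groups}

Let $z$ be a curve point of $X_Q^\fa$, or the closed point, in which case $\cK=k$. The group $\Gamma_Q$ acts on $\fa_\cK$: the subgroup $\Gamma^0_Q$ acts by conjugation, and $c$ acts by $X\mapsto-X^*$. Let $\Sel^\fa_Q(z)$ be the space of classes in $H^1(\Gamma_Q,\fa_\cK^\vee(1))$ that are trivial on $\langle\gamma_v,\sigma_v\rangle$ for all $v\in Q$. There is no condition at $S$.

By Prop.\,\ref{prop:y}(2), $H^0(\Gamma_Q,\fa_\cK^\vee(1))=0$. The invariants under $\langle\gamma_v,\sigma_v\rangle$ have dimension $N$, since the centralizer of $\rho(\gamma_v)$ is the algebra that it generates, and this lies in $\fa$. Now $\Gamma_Q$ is finitely generated and $R_Q$ is noetherian. So cocycles, together with trivializations at $Q$, are the solutions of a finite linear system over the ring of $X_Q^\fa$. At $z$ the solution space has dimension $\dim\Sel_Q^\fa(z)+\dim\fa+N|Q|$. Hence the condition $\Sel_Q^\fa(z)\ne0$ defines a closed subset $Z_Q^\fa\subset X_Q^\fa$. For $Q\subset Q'$ we have $Z_{Q'}^\fa\cap\bar X_Q\subset Z_Q^\fa$.

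\begin{lemma}\label{lem:wiles}
The kernel of $H^1(\Gamma_Q,\fa_\cK)\to\bigoplus_{v\in S}H^1(G_v,\fa_\cK)$ has dimension
$$\dim\Sel_Q^\fa(z)+N|Q|-d_L\dim\fa^++h^0(\Gamma_Q,\fa_\cK)-\sum_{v\in S}h^0(G_v,\fa_\cK).$$
\end{lemma}

\begin{proof}
Apply the Greenberg--Wiles formula to the finite module $\fa\otimes D/\tau^j$ at level $Q_m$, for $\fF$-almost all $m$. A place of $Q_m$ contributes the length $jN$. Each real place contributes $-j\dim\fa^+$, because $\mu$ is totally odd. All the groups involved are computed by finite linear systems over $D$, so we may divide by $j$ and let $j\to\infty$. At the closed point, apply the formula directly.
\end{proof}

\begin{lemma}\label{lem:kill}
Let $z$ be a curve point of $X^\fa_Q$ at which the image of $\rho$ spans $\fa_\cK$. Then $z\notin Z_{Q'}^\fa$ for some $Q'\supset Q$.
\end{lemma}

\begin{proof}
Write $\rho$ for the representation at $z$, and put $\bar G=\Gal(L_1/L)$. We use Guralnick's theorem \cite[Thm.\,A]{Gur}: a finite subgroup of $\GL_m(\bar\F_p)$ with no non-trivial normal $p$-subgroup is completely reducible if $m\le p-2$. A normal subgroup $\bar H$ of $\bar G$ has the faithful semisimple representation $\bar r^{\rm ss}\oplus\bar\ep$ of dimension $N+1$. The absolutely simple $\bar H$-constituents $M$ of $\End(\bar r^{\rm ss})$ and of its twist by $\bar\ep$ have dimension at most $(n-1)^2$. Apply the theorem to the sum of this faithful representation and an extension of the trivial module by $M$. Since $n^2+3\le p-2$, we get
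\begin{equation}\label{eq:gur}
H^1(\bar H,M)=0 .
\end{equation}

\emph{Step 1.} Let $\Gamma'\subset\Gamma^0_Q$ be the kernel of $(\rho,\ep)$, and put $G=\Gamma_Q^0/\Gamma'$. We claim that $H^1(G,\fa_\cK^\vee(1))=0$. The kernel $G_1$ of $G\to\bar G$ is pro-$p$. It has a filtration whose graded pieces are built from $\F_p$-constituents of $\End(\bar r)$. By Prop.\,\ref{prop:y}(2), $\Hom_G(G_1,M)=0$ for every constituent $M$ of $\End(\bar r)(1)$. With \eqref{eq:gur} this gives $H^1(G,M)=0$, and the claim follows by d\'evissage.

\emph{Step 2.} Let $H=\ker(\ep|_{\Gamma^0_Q})$. Call $\gamma\in H$ \emph{regular} if $\bar r(\gamma)$ has distinct eigenvalues. We claim that the $\rho(\gamma)$ with $\gamma$ regular span $\fa_\cK$.

Let $\cE=D[\rho(H)]$, let $H_1$ be the pro-$p$ kernel of $H\to\bar G$, and let $\bar H=H/H_1$. Let $\mathfrak j$ be the ideal generated by $\tau$ and $\rho(H_1)-1$ in the local ring $D[\rho(H_1)]$. Then $\cE/\cE\mathfrak j$ is a quotient of $k'[\bar H]$ whose simple modules are the four constituents of $\bar r$. By \eqref{eq:gur} it is semisimple, so it is the block diagonal algebra. By Prop.\,\ref{prop:y}(1) it is spanned by regular elements. The $D$-span of the regular elements is stable under right multiplication by $H_1$. By Nakayama's lemma it equals $\cE$.

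As in Lem.\,\ref{lem:shape}, the algebra $\cE\otimes\cK$ is conjugate to a sum of blocks containing the diagonal ones. Such an algebra is determined by its invariant subspaces. An $H$-stable subspace of $\cK^N$ is determined by the set of its residual constituents. Conjugation by $\Gamma^0_Q$ fixes each of these constituents, so the subspace is $\Gamma^0_Q$-stable. Hence $\cE\otimes\cK=\fa_\cK$, which proves the claim.

\emph{Step 3.} Let $\xi$ be a cocycle representing a non-zero class in $\Sel_Q^\fa(z)$. By Step 1, $\xi(\Gamma')\ne0$. By Step 2, there are $g\in\Gamma'$ and a regular $\gamma_0$ with $\langle\xi(g),\rho(\gamma_0)\rangle\ne0$. Since $\xi(g\gamma_0)=\xi(g)+\xi(\gamma_0)$, one of $\gamma=\gamma_0$ and $\gamma=g\gamma_0$ satisfies $\langle\xi(\gamma),\rho(\gamma)\rangle\ne0$. As $\rho(\gamma)$ is fixed by $\gamma$, we get $\xi(\gamma)\notin(\gamma-1)\fa_\cK^\vee(1)$.

By Chebotarev's theorem, $\gamma$ is the Frobenius element of a sequence $v=(v_m)$ of new split places, and $q_{v_m}\to1$ because $\ep(\gamma)=1$. A class that is trivial at $v$ is unramified there. So $\Sel^\fa_{Q\cup\{v\}}(z)$ is a subspace of $\Sel^\fa_Q(z)$, and it does not contain $\xi$. Repeat until nothing is left.
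\end{proof}

\subsection{A presentation}

Let $R_v^\square$ be the lifting ring of the trivial representation of $G_v$ of dimension $N$, and put $C=\widehat\bigotimes_{v\in S_0}R_v^\square$. The representations $\alpha_v^{-1}\rho\,\alpha_v$ make $R_Q$ a $C$-algebra. Put
$$r_0=\tfrac{N(N-1)}2+|S_p|\tfrac{N(N+1)}2+|S_0|N^2,\qquad e=1+Nd_L+N|Q|+r_0 .$$

\begin{prop}\label{prop:pres}
There is a presentation $R_Q=C[[x_1,\dots,x_g]]/(F_1,\dots,F_s)$ with
$$1+|S_0|N^2+g-s=e .$$
The matrix $(\partial F_i/\partial x_j)$ has rank $s$ at every curve point outside $Z_Q^\fg$ at which the characters $\psi_{v,1},\dots,\psi_{v,N}$ are distinct for each $v\in S_p$.
\end{prop}

\begin{proof}
First drop the conditions at $S_p$. This gives a ring $R'$ over $C'=\widehat\bigotimes_{v\in S}R_v^\square$. Its relative tangent space at $z$ consists of the cocycles $\xi$ with $\xi(c)=0$, together with trivializations of $\xi$ on each $G_v$, $v\in S$. By Lem.\,\ref{lem:wiles} it has dimension
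\begin{equation}\label{eq:rel}
\dim\Sel^\fg_Q(z)+N|Q|-(d_L-1)\tfrac{N(N-1)}2 .
\end{equation}
Write $R'=C'[[u]]/I$ with a minimal number of variables, which is \eqref{eq:rel} at the closed point. Let $\fm$ be the maximal ideal of $C'[[u]]$.

The universal lift modulo $I+\fm^j$ comes from $G_{Q_m}$ for $\fF$-almost all $m$. At the places of $Q_m$ it is a sum of tame characters. These lift modulo $\fm I+\fm^j$ for $\fF$-almost all $m$, because $q_{v_m}\to1$. So the obstruction to lifting it compatibly with the data at $S$ lies in the part of the relative $H^2$ that is locally trivial at $Q_m$. By Poitou--Tate duality this part is dual to $\Sel_Q^\fg$ at the closed point. The usual argument \cite[\S\,2.2]{CHT} shows that $I$ is generated by as many elements as the dimension of that space. Thus we may take the number of variables minus the number of relations to be $N|Q|-(d_L-1)N(N-1)/2$. By \eqref{eq:rel}, the Jacobian in $u$ has maximal rank outside $Z_Q^\fg$.

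Now impose the conditions at $v\in S_p$. The maximal pro-$p$ quotient of $G_v$ is a Demushkin group with $f_v+2$ generators and one relation. The first generator generates the torsion of the abelianization. A lift as in the definition of $R_Q$ is therefore given by $f_v+2$ upper triangular matrices, the first one unipotent, subject to the $N(N-1)/2$ off-diagonal entries of the relation. Variables exceed equations by $(f_v+1)N(N+1)/2$.

The Jacobian in the off-diagonal variables has cokernel $H^2(G_v,\mathfrak n)$, where $\mathfrak n$ is the space of strictly upper triangular matrices. Since $\bar\ep|_{G_v}=1$, local duality shows that this vanishes in characteristic $p$ when the $\psi_{v,i}$ are distinct. Combining the local and global presentations gives a block triangular Jacobian and the stated count.
\end{proof}

\subsection{The size of the bad locus}

Let $\cB_Q\subset\Spec R_Q$ be the closed set of points at which $\rho$ is not absolutely irreducible, or $\psi_{v,i}=\psi_{v,j}$ for some $v\in S_p$ and $i\ne j$, or the Jacobian of Prop.\,\ref{prop:pres} has rank less than $s$.

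\begin{prop}\label{prop:bad}
There is a Taylor--Wiles system $Q$ with $\dim\cB_Q\le e-2$.
\end{prop}

\begin{proof}
For a closed set $Z\subset\bar X_Q$ put $\cd Z=Nd_L+N|Q|-\dim Z$. By \eqref{eq:cut}, a closed set $Z'\subset\bar X_{Q'}$ satisfies
\begin{equation}\label{eq:mono}
\cd Z'\ge\cd(Z'\cap\bar X_Q).
\end{equation}
The closed point has $\cd\ge Nd_L\ge\kappa$.

\emph{A tangent space bound.} Let $z$ be a curve point of $X_Q^\fa$ outside $Z_Q^\fa$. The dimension of a component through $z$ is at most the dimension of the space of continuous derivations into $\cK$ at $z$. We bound this space by restricting to the local data $(\rho|_{G_v},\alpha_v)_{v\in S}$.

The ring that classifies these data, with $\rho$ valued in $\fa$, has embedding dimension at most $\sum_{v\in S_p}f_v\dim(\fa\cap\fb_v)+O(1)$. Indeed, $\bar r|_{G_v}$ is trivial, so a first order lift at $v\in S_p$ is a homomorphism $G_v\to\fa\cap\fb_v$ together with a lift of $\bar\alpha_v$. By Lem.\,\ref{lem:wiles}, the derivations that kill the local data form a space of dimension at most $N|Q|-d_L\dim\fa^++O(1)$. Since $\dim\fb_v-\dim\fg^+=N$, every component $Z$ of $X_Q^\fa$ not contained in $Z_Q^\fa$ satisfies
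\begin{equation}\label{eq:tangent}
\cd Z\ge[L^+:F]\,\kappa(\fa)-O(1).
\end{equation}
Now take $\fa=\fg$ and impose $\psi_{v,i}=\psi_{v,j}$. This lowers the local embedding dimension by at least $f_v$. So the components of this locus that are not contained in $Z_Q^\fg$ have $\cd\ge\kappa-O(1)$.

\emph{Induction on the shape.} We show that for each $j<N^2$ there is a $Q$ with $\cd Y_Q(j)\ge\kappa-O(1)$. By \eqref{eq:mono} such a bound persists when $Q$ is enlarged. For $j<\dim\fa_0$ the set is empty. Suppose that the bound holds for $j-1$ and $Q$, and let $\fa$ be a shape of dimension $j$.

As $Q'\supset Q$ grows, the closed sets $Z^\fa_{Q'}\cap\bar X_Q$ decrease. Choose $Q'$ for which this set is minimal. By Lem.\,\ref{lem:kill} it has no curve point outside $Y_Q(j-1)$. Hence
\begin{equation}\label{eq:Z}
\cd Z^\fa_{Q'}\ge\kappa-O(1)
\end{equation}
by \eqref{eq:mono}. Together with \eqref{eq:tangent} this gives $\cd X^\fa_{Q'}\ge\kappa-O(1)$. Treat the finitely many shapes of dimension $j$ in this way and apply Lem.\,\ref{lem:shape}. This completes the induction.

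The proof of \eqref{eq:Z} also applies to $\fa=\fg$. So there is a $Q$ for which $Y_Q(N^2-1)$, $Z_Q^\fg$ and the loci $\psi_{v,i}=\psi_{v,j}$ all have $\cd\ge\kappa-O(1)$. By Prop.\,\ref{prop:pres} their union contains $\cB_Q\cap\bar X_Q$. Thus $\dim\cB_Q\le e-\kappa+O(1)$, and we conclude by \eqref{eq:big}.
\end{proof}

\section{\bf The main result on automorphy}\label{sec:main-aut}

Fix $Q$ as in Prop.\,\ref{prop:bad}, and write $\cB=\cB_Q$.

\subsection{The components of the deformation space}

Let $\chi$ be $1$ or $\chi_0$. Let $C^\chi$ be the quotient of $C$ on which each $\sigma\in I_v$, $v\in S_0$, has characteristic polynomial $\prod_i(X-\chi_{v,i}(\sigma))$. We use the following facts from \cite[Prop.\,3.1]{Tay} and \cite[Lem.\,3.3]{BLGHT}; see also \cite[\S\,6.2]{ACC}.
\begin{itemize}
\item Every component of $\Spec C^\chi$ has dimension $1+|S_0|N^2$ and a generic point of characteristic zero.
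\item $\Spec C^{\chi_0}$ is irreducible.
\item Each generic point of $\Spec C^1/\varpi$ lies on only one component of $\Spec C^1$.
\end{itemize}
Put $X^\chi=\Spec R_Q\otimes_CC^\chi$. The schemes $X^1$ and $X^{\chi_0}$ have the same special fibre.

\begin{prop}\label{prop:irred}
Let $\cC$ be a component of $\Spec C^\chi$. Its preimage $X_\cC\subset X^\chi$ is irreducible of dimension $e$, and it is flat over $\cC$ outside $\cB$.
\end{prop}

\begin{proof}
Let $A$ be the ring of $\cC$ or its normalization. It is a complete local domain, and $A\to A[[x]]$ is a regular homomorphism. At a point outside $\cB$, the Jacobian condition makes $F_1,\dots,F_s$ part of a regular system of parameters in the local ring of the fibre. So there $A[[x]]/(F)$ is flat over $A$, with regular fibres, and has codimension $s$ in $A[[x]]$.

Take $A$ to be the normalization. Then $\Spec A[[x]]/(F)$ is normal outside the preimage of $\cB$. Its components have dimension at least $e$, so none lies in that preimage, and all have dimension exactly $e$. Grothendieck's connectedness theorem \cite[XIII, Thm.\,2.1]{SGA2} says that the zero locus of $s$ non-units in a complete local domain of dimension $e+s$ stays connected when a closed set of dimension less than $e-1$ is removed. So the complement of the preimage of $\cB$ is connected and normal, hence irreducible. It is dense, and its closure maps onto $X_\cC$ by a finite map.
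\end{proof}

\subsection{The automorphic locus}

Put $\Lambda_Q=\Lambda[[\Z_p^{N|Q|}]]$, a ring of dimension $e-r_0$. It surjects onto each $\Lambda[\Delta_{Q_m}]$. Define
$$\cM^\chi=\varprojlim_{\mathfrak c}\ \prod_\fF\cM^\chi_{Q_m}/\mathfrak c ,$$
where $\mathfrak c$ runs over the open ideals of $\Lambda_Q$. By (A1), $\cM^\chi$ is finite free over $\Lambda_Q$. Its quotient by the augmentation ideal of $\Z_p^{N|Q|}$ is $\cM^\chi_\emptyset$, and $\cM^{\chi_0}/\varpi=\cM^1/\varpi$.

Let $P$ be the universal ring for a pseudocharacter $\theta$ of $\Gamma_Q^0$ lifting $\tr\bar r$, together with residually trivial characters $\psi_{v,i}$ of $G_v$, $v\in S_p$, that kill the $p$-power torsion. It is noetherian \cite{Che}, and it maps to $R_Q$. By (A2), $P$ acts on $\cM^\chi$. Its image $\T^\chi$ contains the image of $\Lambda_Q$ and satisfies the identities of (A2). Since $\cM^\chi$ is faithful over $\T^\chi$ and finite free over $\Lambda_Q$, every component of $\Spec\T^\chi$ has dimension $e-r_0$.

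Let $\cA^\chi\subset X^\chi$ be the preimage of $\Spec\T^\chi\subset\Spec P$. The closed sets $\cA^1$ and $\cA^{\chi_0}$ have the same special fibre, which is the preimage of the support of $\cM^1/\varpi$.

\begin{lemma}\label{lem:lift}
Let $z\in\cA^\chi$ be a point at which $\rho$ is absolutely irreducible and the $\psi_{v,i}$ are distinct for each $v\in S_p$. Then $z$ lies on an irreducible closed subset of $\cA^\chi$ of dimension $e$.
\end{lemma}

\begin{proof}
Let $\mathfrak p$ be the image of $z$ in $\Spec\T^\chi$. Let $B$ be the quotient of $\T^\chi$ by a minimal prime contained in $\mathfrak p$. Choose an algebraically closed field $\Omega\supset B$ with a valuation ring $\cO_\Omega$ that dominates $B_{\mathfrak p}$ and whose residue field contains that of $z$.

Over $\Omega$, the pseudocharacter $\theta$ is the trace of a representation $\rho_\Omega$. It is irreducible, because the trace form already has rank $N^2$ at $\mathfrak p$. The trace form embeds $\cE=B[\rho_\Omega(\Gamma^0_Q)]$ in $B^{N^2}$. So $\cE$ is finite over $B$, and $\Gamma^0_Q\to\cE^\times$ is continuous.

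By (A2), $\rho_\Omega$ has a pairing as in \eqref{eq:pol}, up to the sign of its symmetry, and the products $\prod_i(\rho_\Omega(g_i)-\psi_{v,i}(g_i))$ vanish. The $\psi_{v,i}$ are distinct, so $\rho_\Omega|_{G_v}$ has a stable flag with graded pieces $\psi_{v,1},\dots,\psi_{v,N}$ in this order \cite[Lem.\,6.2.11]{ACC}.

Choose an $\cE$-stable $\cO_\Omega$-lattice. Its reduction is isomorphic to the representation $\rho_z$ at $z$. By irreducibility, a suitable multiple of the pairing reduces to $J$. The pairing is therefore symmetric, and there is a basis lifting the basis at $z$ in which it equals $J$. The flags reduce to stable flags of $\rho_z$ with the same ordered characters. Such flags are unique, so they are the flags of $z$. We can thus lift the matrices $\alpha_v$ as well. We obtain a tuple $(\rho,(\alpha_v))$ over $\cO_\Omega$ that specializes to $z$, with $\rho\simeq\rho_\Omega$, satisfying \eqref{eq:pol}, and triangular at $S_p$ with diagonal $(\psi_{v,i})$.

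Consider the affine $B$-scheme of finite type that classifies an algebra map $\cE\to M_N$ and invertible matrices $(\alpha_v)_{v\in S}$. The $\Omega$-points with the properties just listed form one orbit under the product of ${\rm O}(J)$, a Borel subgroup for each $v\in S_p$, and $\GL_N$ for each $v\in S_0$. Stabilizers are finite, so the orbit has dimension $r_0$. Let $\cY$ be its reduced closure.

The representation $\rho_z$ factors through $\cE$, since its trace form is non-degenerate. We have just shown that $z$ gives a point of $\cY$. Hence so does its specialization $\bar z=(\bar r,(\bar\alpha_v))$. By the dimension formula, each component of $\cY$ through $\bar z$ has local dimension $\dim B+r_0=e$ there. As $B$ is excellent, the completion $\widehat\cO_{\cY,\bar z}$ is equidimensional of dimension $e$.

This completion carries a tuple classified by $R_Q\otimes_CC^\chi$. The classifying map is surjective, because $B$ is topologically generated by values of $\theta$ and of the $\psi_{v,i}$. So $\Spec\widehat\cO_{\cY,\bar z}$ is a closed subset of $\cA^\chi$, and it contains $z$.
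\end{proof}

\subsection{Automorphy of all lifts}

\begin{thm}\label{thm:aut}
We have $\cA^1=X^1$. Consequently $r^{\rm ss}$ is attached to an automorphic representation of the definite unitary group $\mathbf G$.
\end{thm}

\begin{proof}
By (A3), $r_\pi$ is a point of $\cA^1$. It is absolutely irreducible and has distinct diagonal characters. By Lem.\,\ref{lem:lift}, $\cA^1$ has dimension $e$. Its special fibre has dimension at least $e-1$, so it contains a point outside $\cB$. This point lies on $\cA^{\chi_0}$, and Lem.\,\ref{lem:lift} shows that $\cA^{\chi_0}$ has dimension $e$. By Prop.\,\ref{prop:irred}, $\cA^{\chi_0}=X^{\chi_0}$. Hence $\cA^1$ contains the whole special fibre of $X^1$.

Let $\cC$ be a component of $\Spec C^1$, and let $z$ be a generic point of the special fibre of $X_\cC$. It has dimension at least $e-1$, so $z\notin\cB$. By flatness, $z$ lies over a generic point of the special fibre of $\cC$. Therefore $X_\cC$ is the only component of $X^1$ through $z$. Lem.\,\ref{lem:lift} now gives $X_\cC\subset\cA^1$. This proves the first claim.

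In particular, $r$ defines a point of the support of $\cM^1$. Since $r(\sigma_v)=1$ for $v\in Q$, the group $\Z_p^{N|Q|}$ maps to $1$ at this point, by (A2). So the point lies in the support of $\cM^1_\emptyset$. By Prop.\,\ref{prop:y}(3) and (A3), it is classical.
\end{proof}

\section{\bf $L$-functions and Selmer groups}

\subsection{Critical points and a combinatorial lemma}\label{sec:critical}

For $\rho_1,\rho_2$ as in (Ord), put
$$\ell=2\min\{|h_1-h_2|:\ v\mid p,\ h_i\in H_{i,v}\}.$$
Let $\delta_i$ be the least positive difference of two elements of one of the sets $H_{i,v}$, with $\delta_i=\infty$ if $n_i=1$. Note that $w\equiv\ell\bmod2$.

Suppose that the $\rho_i$ are attached to unitary cuspidal representations $\sigma_i$, with the expected Hodge--Tate weights. Then the numbers $2h$, $h\in H_{i,v}$, are the cuspidal parameters of \cite{HR}, and $\ell$ is the cuspidal width. We have
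$$L(V,0)=L(-\tfrac w2,\sigma_1\times\sigma_2),\qquad L(V^\vee(1),0)=L(1+\tfrac w2,\sigma_1^\vee\times\sigma_2^\vee).$$
For $w>0$ the second value is non-zero, so Bloch and Kato predict that $H^1_f(F,V)=0$. If $\ell>0$, the two values are critical exactly when $w<\ell$ \cite[\S\,7]{HR}.

\begin{lemma}\label{lem:comb}
Suppose that $\delta_1,\delta_2\ge2$ and $w\ge2$. A balancing integer exists in each of the following cases, where $h_{\max}$ is the largest element of the sets $H_{1,v}$.
\begin{enumerate}
\item $w\le\min(\ell,\delta_1+\delta_2)-2$.
\item $n_2=1$, $w/2<h_{\max}$, and no set $H_{1,v}$ contains $w/2$ or $w/2-1$.
\item $n_2=1$, $n_1\ge2$, $w/2>h_{\max}+\delta_1+1$, and $\delta_1+1$ is not a difference of two elements of any set $H_{1,v}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $H_{i,v}=-H_{i,v}$, the sum in Def.\,\ref{def:bal} is $\Sigma_1+\Sigma_2+2\Sigma_3$, where
$$
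\Sigma_1=\sum\sgn(h_1-h_1'+t),\quad \Sigma_2=\sum\sgn(h_2-h_2'+t-w),\quad \Sigma_3=\sum\sgn(h_1-h_2+t-\tfrac w2).
$$
The sums run over $v$ and over $h_i,h_i'\in H_{i,v}$. The distinctness condition asks that none of these signs be zero and that $h_1-h_2+w/2\ne0$. This is immediate for each choice of $t$ below.

(1) Choose $t$ with $0<t<\delta_1$ and $0<w-t<\delta_2$. Then $\Sigma_1=dn_1$ and $\Sigma_2=-dn_2$. As $|t-w/2|<\ell/2$, we have $\Sigma_3=0$. The total is $d(n_1-n_2)$.

(2) Take $t=1$. Then $\Sigma_1=dn_1$ and $\Sigma_2=-d$. The number $-\Sigma_3$ counts the pairs $(v,h_1)$ with $|h_1|<w/2-1$, so $0\le-\Sigma_3<dn_1$.

(3) Take $t=\delta_1+1$. Then $\Sigma_2=-d$, $\Sigma_3=-dn_1$ and $\Sigma_1=dn_1+2m$, where $m$ counts the pairs with $h_1'-h_1=\delta_1$. The total is $2m-dn$, and $0<m<dn_1$.
\end{proof}

\subsection{The main result on Selmer groups}

\begin{thm}\label{thm:main}
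Let $F$ be totally real, and let $p>2(n_1+n_2)^2$ split completely in $F$. Let $\rho_1,\rho_2$ satisfy {\rm (Ord), (NA), (Im1)} and {\rm (Im2)}. Suppose that a balancing integer exists, as it does in each case of Lem.\,\ref{lem:comb}. Then:
\begin{enumerate}
\item $\Sel_\Sigma(V)=0$ for every $\Sigma$. In particular $H^1_f(F,V)=0$.
\item We have
$$\dim H^1_f(F,V^\vee(1))=\sum_{v\mid\infty}\dim H^0(G_v,V)-\sum_{v\mid p}\dim V_v^+ .$$
The map $H^2(G_{F,\Sigma},V^\vee(1))\to\bigoplus_{v\in\Sigma}H^2(G_v,V^\vee(1))$ is injective.
\item If $w<\ell$ and every complex conjugation has trace zero on $V$, then
$$H^1_f(F,V)=H^1_f(F,V^\vee(1))=0 .$$
\end{enumerate}
\end{thm}

For automorphic $\rho_i$ with $\ell>0$, one of the $n_i$ is even, and the trace condition in (3) holds by \cite{CLH}. The injectivity in (2) is the vanishing predicted by Jannsen \cite{Jan}.

\begin{proof}
Suppose that $\Sel_\Sigma(V)\ne0$, and let $t$ be balancing. By Thm.\,\ref{thm:aut} and \eqref{eq:isobaric}, $r^{\rm ss}$ is attached to an isobaric sum of unitary cuspidal representations over $L$. Fix an isomorphism $\bar\Q_p\simeq\mathbb C$ and an unramified place of $L$ with residue field of order $q$. By Jacquet and Shalika \cite[Cor.\,2.5]{JS}, the Satake parameters there have absolute value less than $q^{1/2}$. So all Frobenius eigenvalues of $r$ have absolute value less than $q^{N/2}$.

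On the other hand, $r$ contains $\rho_1\psi\phi$. The determinant of $\rho_1$ is $\ep^{-n_1w_1/2}$ up to a character of finite order, and $\phi$ has motivic weight $N-1-w_1+t$. So the determinant of Frobenius on $\rho_1\psi\phi$ has absolute value $q^{n_1(N-1+t)/2}$. Since $t\ge1$, this is at least $q^{n_1N/2}$, a contradiction. This proves (1).

By (Im1) and (Im2), neither $V$ nor $V^\vee(1)$ has invariants. The formula in (2) is then the Poitou--Tate formula for $H^1_f$ \cite[II.2.2.2]{FPR}. The kernel of the map in (2) is dual to the space of locally trivial classes in $H^1(G_{F,\Sigma},V)$, which is contained in $\Sel_\Sigma(V)$. In case (3), exactly half of the Hodge--Tate weights of $V$ at each $v\mid p$ are negative. Both sums in (2) then equal $dn_1n_2/2$.
\end{proof}

\subsection{Examples}

\subsubsection{\bf Large residual image}
Suppose that each $\rho_i$ is either a representation $\rho_i^0$ into $\GL_{n_i}$ or $\GSp_{n_i}$, or a Tate twist of a symmetric power of a representation $\rho_i^0$ into $\GL_2$. Let $\mathcal G_i$ be the target group of $\rho_i^0$, and let $\mathcal G_i'$ be its derived group. We say that the image is \emph{large} if the following holds for some finite fields $k_i$: an open subgroup of $G_F$ containing the inertia groups above $p$ has image in $\mathcal G_1(k_1)\times\mathcal G_2(k_2)$, and this image contains $\mathcal G'_1(k_1)\times\mathcal G'_2(k_2)$.

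\begin{lemma}\label{lem:large}
Assume {\rm (Ord)}. Suppose that the $\rho_i^0$ are crystalline above $p$, that the image is large, and that $n_1n_2$ is even. Suppose that $w\ge3$, or that $w=2$ and $n_1,n_2\ge2$. If $p$ is large in terms of $n$ and the Hodge--Tate weights, then {\rm (NA), (Im1)} and {\rm (Im2)} hold.
\end{lemma}

\begin{proof}
A crystalline character of $G_{\Q_p}$ whose weight lies strictly between $0$ and $p-1$ is ramified modulo $\varpi$. This gives (NA).

Put $\mathcal G'=\mathcal G_1'\times\mathcal G_2'$. The group $\mathcal G'(k_1\times k_2)=\mathcal G_1'(k_1)\times\mathcal G_2'(k_2)$ is perfect, so it lies in the image of $G_{F(\zeta_{p^\infty})}$. As a representation of $\mathcal G'$, $\bar W$ is the sum of two non-isomorphic irreducible representations, and its weights are distinct because $n_1n_2$ is even. Take a non-zero linear form on $\End(\bar\rho_1)\oplus\End(\bar\rho_2^\vee)$ and multiply it by the discriminant of the characteristic polynomial. The result is a non-zero function of bounded degree on $\mathcal G'$. By the Lang--Weil estimate it does not vanish on all of $\mathcal G'(\F_p)$. This gives (Im1).

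Let $x$ generate $\F_p^\times$, and take an inertia element above $p$ on which $\bar\ep$ equals $x^{-2}$. Its image under $\bar\rho_i$ is $x^{w_i}$ times the image of an element of $\mathcal G_i'(k_i)$. So there is a $g\in G_F$ with $\bar\ep(g)=x^{-2}$ and $\bar\rho_i(g)=x^{w_i}$. The ratios of the eigenvalues of $g$ on either module $U$ of (Im2) are $x^{jw}$ with $|j|\le2$. For $w\ge3$ none of them is $x^{-2}$, and (Im2) follows. For $w=2$, a common factor would relate a summand involving both $\rho_1$ and $\rho_2$ to a summand involving only one of them. Both groups $\mathcal G_i'(k_i)$ act non-trivially on each constituent of the first, whereas one of them acts trivially on the second. So there is no common factor.
\end{proof}

\subsubsection{\bf Symmetric powers of two modular forms}
Let $f$ and $g$ be non-CM newforms of distinct weights $k_f,k_g\ge3$. Let $a,b\ge1$ be integers, not both even. Take $\rho_1$ and $\rho_2$ to be Tate twists of $\Sym^a\rho_f$ and $\Sym^b\rho_g$. Then $\delta_1=k_f-1$, $\delta_2=k_g-1$ and $\ell\le\max(\delta_1,\delta_2)$. The image is large for all but finitely many $p$ \cite[\S\,3]{Loe}.

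By Thm.\,\ref{thm:main} and Lem.\,\ref{lem:large}, the following holds at every sufficiently large prime at which $f$ and $g$ are ordinary: the Bloch--Kato Selmer group vanishes at each critical point of $L(s,\Sym^af\times\Sym^bg)$ at distance at least $3/2$ from the centre. For $a=b=1$ this is in the range of \cite{KLZ}. The same argument applies to pairs of ordinary representations with large image in $\GSp_{n_1}\times\GSp_{n_2}$ or in $\GL_{n_1}\times\GL_{n_2}$, for the weights allowed by Lem.\,\ref{lem:comb}.

\end{document}
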